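\documentclass[12pt]{article}
\usepackage[a4paper,margin=0.82in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cprof}{\mathfrak C}
\newcommand{\Kprof}{\mathfrak K}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\title{Hilbert Rigidity of the Convex-Hull Inequality\\ for the $\gamma_2$-Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We prove that a Banach space $X$ and its dual both satisfy Talagrand's
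inequality $\gamma_2(\conv T)\le K\gamma_2(T)$ if and only if $X$ is
log-Hilbertian: every $n$-dimensional subspace splits, with uniform
constants, into a Euclidean space and a space of dimension $O(\log n)$.
If the inequality is assumed in $X$ alone, then for large $n$ every
$n$-dimensional subspace is $(CK)^{\log n/\log\log n}$-Euclidean.  Up to
a constant factor in the exponent, this rate is attained by $2$-smooth
spaces with a symmetric basis.  Among nonatomic Banach lattices, and among
spaces of the form $\ell_2(X_0)$, the inequality characterizes Hilbert
space.  The same conclusions hold for the weaker estimate in Talagrand's
Research Problem~2.11.3.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

We work over the reals.  The unit balls of $X$ and $\ell_2^n$ are $B_X$
and $B_2^n$.  The letters $c,C$ and the symbols $\lesssim,\asymp$ refer to
absolute positive constants unless a dependence is indicated.  We denote
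by $\log_{(k)}$ the $k$th iterate of $t\mapsto\log(t+2)$.  A
finite-dimensional space $E$ is $L$-Euclidean if its Banach--Mazur
distance $d(E)$ from $\ell_2^{\dim E}$ is at most $L$, and
\[
 \Delta_X(n)=\sup\{d(E):E\subseteq X,\ \dim E\le n\}.
\]

Let $N_0=1$ and $N_n=2^{2^n}$ for $n\ge1$.  As in
\cite[Section~2.7]{Talagrand2021}, the chaining functional of a metric
space $W$ is
\[
 \gamma_2(W)=\inf\sup_{x\in W}\sum_{n\ge0}2^{n/2}\diam\bigl(\mathcal A_n(x)\bigr).
\]
The infimum runs over admissible sequences, that is, successively finer
partitions $\mathcal A_n$ of $W$ into at most $N_n$ cells.

The majorizing measure theorem implies that
$\gamma_2(\conv T)\lesssim\gamma_2(T)$ in Hilbert space
\cite[Theorem~2.11.1]{Talagrand2021}.  For a Banach space $X$, define
\[
 \Cprof_X=\sup_{T\subseteq X}\frac{\gamma_2(\conv T)}{\gamma_2(T)},
 \qquad
 \Kprof_X=\sup_{T\subseteq B_X}\frac{\gamma_2(\conv T)}{\sqrt{\log|T|}},
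\]
where $T$ is finite and $|T|\ge2$.  Then $1\le\Kprof_X\lesssim\Cprof_X$.
Talagrand asked whether these constants are finite in every $2$-smooth
space \cite[Research Problem~2.11.3]{Talagrand2021}.  Zhang and Zhao
\cite{ZhangZhao2026} showed that both are infinite whenever the cotype
index of $X$ exceeds $2$.  They also record a further question of
Talagrand: does $\Cprof_X<\infty$ characterize Hilbert space?  We
determine how close to Hilbert space such a space must be.

Following Johnson and Naor \cite{JohnsonNaor2010}, call $X$
\emph{log-Hilbertian} if there is $L$ such that every $n$-dimensional
subspace of $X$ carries a projection of norm at most $L$ whose range is
$L$-Euclidean and whose kernel has dimension at most $L\log(n+2)$.

\begin{theorem}\label{thm:dual}
For every Banach space $X$, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $\Cprof_X<\infty$ and $\Cprof_{X^*}<\infty$.
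\item[\rm(ii)] $\Kprof_X<\infty$ and $\Kprof_{X^*}<\infty$.
\item[\rm(iii)] $X$ is log-Hilbertian.
\end{enumerate}
\end{theorem}

Log-Hilbertian spaces satisfy the Johnson--Lindenstrauss lemma, and they
include the $2$-convexified Tsirelson space, which is not isomorphic to a
Hilbert space \cite[Section~3]{JohnsonNaor2010}.  Iterating the definition
shows that $\Delta_X(n)=O(\log_{(k)}n)$ for every $k$.  Without the
assumption on the dual, the rate is very different.

\begin{theorem}\label{thm:rate}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item[\rm(a)] If $\Kprof_X<\infty$, then for all sufficiently large $n$,
\[
 \Delta_X(n)\le(C\Kprof_X)^{\log n/\log\log n}.
\]
\item[\rm(b)] For every $\lambda\ge2$ there is a $2$-smooth space
$X_\lambda$ with a symmetric basis such that
$\Cprof_{X_\lambda}\le C\lambda$ and, for all sufficiently large $n$,
\[
 \Delta_{X_\lambda}(n)\ge\lambda^{\log n/(25\log\log n)}.
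\]
\end{enumerate}
\end{theorem}

Thus, for large $K$, the extremal distortion under either of Talagrand's
estimates with constant $K$ is $K^{\Theta(\log n/\log\log n)}$.  For
function lattices, on the other hand, his rigidity question has a positive
answer.

\begin{corollary}\label{cor:lattice}
Let $X$ be a nonatomic Banach lattice, or let $X=\ell_2(X_0)$ for a Banach
space $X_0$.  Each of the conditions $\Kprof_X<\infty$ and
$\Cprof_X<\infty$ holds if and only if $X$ is isomorphic to a Hilbert
space.
\end{corollary}

The starting point is a randomized, additive form of the product principle
of \cite{ZhangZhao2026}, which we apply to ellipsoids inside random
polytopes.  It yields a cotype $2$ inequality for Gaussian vectors of
small weak variance, and an inequality of Hilbert--Schmidt type for entropy
numbers.  The last step towards (iii) adapts the separation arguments of
Hilbertian factorization theory \cite{Kwapien1972,Pisier1986}.  The
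analogous rigidity problem for the Johnson--Lindenstrauss lemma was studied
in \cite{JohnsonNaor2010}.  For entropy and chaining of convex sets, see
\cite{CarlKyreziPajor1999,Pisier1989,vanHandel2018}.

\section{A multilevel principle for ellipsoids}\label{sec:ellipsoids}

Throughout, $g_i$ are independent standard Gaussians and $\delta_i$ are
independent random signs.  For a random vector $\xi$ in $X$, put
\[
 \|\xi\|_{L^p}=(\E\|\xi\|^p)^{1/p},\qquad
 \sigma(\xi)=\sup_{f\in B_{X^*}}(\E f(\xi)^2)^{1/2}.
\]
We use symmetrization, contraction, Gaussian concentration and Dudley's
bound as in \cite{LedouxTalagrand1991}.

For an operator $u$, let $\varepsilon_l(u)$ be the infimum of the radii
for which $N_l$ balls cover the image of the unit ball.  In particular,
$\varepsilon_0(u)=\|u\|$.  For $u:\ell_2^n\to X$ with columns $x_i=ue_i$,
set
\[
 h(u)^2=\sum_{l\ge0}2^l\varepsilon_l(u)^2,\qquad
 a(u)^2=\sum_{i=1}^n\|x_i\|^2,\qquad
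 \ell(u)=\Bigl\|\sum_{i=1}^ng_ix_i\Bigr\|_{L^2}.
\]
Both $a(u)$ and $\ell(u)$ are at least $\|u\|$.  The next estimate reverses
Talagrand's ellipsoid theorem \cite[Section~4.1]{Talagrand2021} in an
arbitrary norm.

\begin{proposition}\label{prop:ellipsoid}
For every $u:\ell_2^n\to X$, we have $h(u)\lesssim\gamma_2(u(B_2^n))$.
\end{proposition}

\begin{proof}
Assume $u\ne0$, and fix $c_1,\ldots,c_m>0$ with $\sum c_l^2\le1/4$.
Choose $N_{l+2}$ points of $B_2^n$ whose images are
$\varepsilon_{l+2}(u)/2$-separated, and let $y_l$ be uniform on these
points.  Take all the variables independent and put
$\xi=\sum_lc_l\delta_ly_l$.  Since $\E\|\xi\|_2^2\le1/4$, we have
$\xi\in B_2^n$ with probability at least $3/4$.

Fix an admissible sequence for $u(B_2^n)$.  Call a cell of $\mathcal A_l$
small if its diameter is less than $c_l\varepsilon_{l+2}(u)/2$.  Given all
variables except $y_l$, at most one value of $y_l$ places $u\xi$ in a given
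small cell.  Hence $u\xi$ belongs to some small cell with probability at
most $\sum_{l\ge1}N_l/N_{l+2}<1/2$.  Some point of the ellipsoid therefore
avoids all small cells, and
\[
 \gamma_2(u(B_2^n))\ge\frac12\sum_{l=1}^mc_l2^{l/2}\varepsilon_{l+2}(u).
\]
Optimize over $(c_l)$ and $m$.  The first three terms of $h(u)^2$ are
controlled by $\|u\|\le\gamma_2(u(B_2^n))$.
\end{proof}

We attach a sampling model to every $u:\ell_2^n\to X$ with $a(u)\le1$.
Choose a random index $I$ with
$p_i=\Prob(I=i)\ge\frac12(\|x_i\|^2+1/n)$, and an independent sign
$\delta$.  Put
\begin{equation}\label{eq:model}
 Z=\delta\,p_I^{-1/2}x_I,\qquad V_s=s^{-1/2}\sum_{i=1}^sg_iZ_i,
\end{equation}
where the $Z_i$ are independent copies of $Z$.  Then
\[
 \|Z\|\le\sqrt2,\qquad \E\|Z\|^2=a(u)^2,\qquad
 \E f(Z)^2=\|u^*f\|_2^2,\qquad f(Z)^2\le2n\|u^*f\|_2^2.
\]
Symmetrization and contraction give
\begin{equation}\label{eq:covariance}
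 \E\sup_{f\in B_{X^*}}
 \Bigl|\frac1s\sum_{i=1}^sf(Z_i)^2-\|u^*f\|_2^2\Bigr|
 \lesssim s^{-1/2}\,\E\|V_s\|.
\end{equation}

The next lemma rests on the known fact that a random polytope contains a
floating body of the underlying distribution; see \cite{GKKMR2022}.

\begin{lemma}\label{lem:polytope}
Let $n\ge3$, $p=\log n$, and $u:\ell_2^n\to X$ with $a(u)\le1$.  If $V$ is
$\sum g_ix_i$ or one of the vectors $V_s$, then
$h(u)\lesssim\Kprof_X\|V\|_{L^p}$.
\end{lemma}

\begin{proof}
Let $\|u^*f\|_2=1$.  The variable $s^{-1}\sum f(Z_i)^2$ has mean one and
is at most $2n$, so it is at least $1/2$ with probability at least
$1/(4n)$.  Since $\Prob(g_1\ge\sqrt p)\gtrsim1/n$, in both cases
\[
 \Prob\bigl(f(V)\ge\sqrt{p/2}\bigr)\ge cn^{-2}.
\]
For $R=C\|V\|_{L^p}$ with $C$ large, Markov's inequality gives
$\Prob(\|V\|>R)\le cn^{-2}/2$.

The $\varepsilon$-net theorem \cite{HausslerWelzl1987} states that, with
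positive probability, $C(n/\varepsilon)\log(2/\varepsilon)$ independent
samples from a distribution on $\mathbb R^n$ meet every half-space of
measure at least $\varepsilon$.  Apply it to the law of $V$ conditioned on
$\|V\|\le R$.  We obtain $T\subseteq RB_X\cap u(\ell_2^n)$, with
$|T|\le n^C$, that meets all the half-spaces above.  Comparing support
functions gives $\sqrt{p/2}\,u(B_2^n)\subseteq\conv T$.  Thus
$\gamma_2(u(B_2^n))\lesssim\Kprof_XR$, and
Proposition~\ref{prop:ellipsoid} applies.
\end{proof}

By homogeneity and Gaussian concentration, every $u:\ell_2^n\to X$ with
$n\ge3$ satisfies
\begin{equation}\label{eq:gaussian}
 h(u)\lesssim\Kprof_X\bigl(\ell(u)+\sqrt{\log n}\,\|u\|\bigr).
\end{equation}

\begin{proposition}\label{prop:cotype}
Let $G_1,\ldots,G_r$ be independent centered Gaussian vectors in a
finite-dimensional subspace of $X$.  Then
\[
 \sum_{i=1}^r\E\|G_i\|^2\lesssim\Kprof_X^2
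 \Bigl(\E\Bigl\|\sum_{i=1}^rG_i\Bigr\|^2+4^r\sum_{i=1}^r\sigma(G_i)^2\Bigr).
\]
\end{proposition}

\begin{proof}
Put $\mu_i=\E\|G_i\|$ and $k_i=2^{r+i}$.  Let $u_i:\ell_2^{k_i}\to X$ have
columns distributed as $k_i^{-1/2}G_i$, all columns being independent.
Let $u$ be the concatenation of $u_1,\ldots,u_r$.  It has
$n\le2\cdot4^r$ columns.

By the Chevet--Gordon inequalities \cite{Gordon1985}, the expected maximum
and minimum of $\sqrt{k_i}\|u_iy\|$ over the unit sphere lie within
$\sqrt{k_i}\,\sigma(G_i)$ of $\mu_i$.  With Gaussian concentration, this
shows that
\[
 \omega_i=\max_{\|y\|_2=1}\bigl|\sqrt{k_i}\|u_iy\|-\mu_i\bigr|
 \quad\text{satisfies}\quad
 \E\omega_i^2\lesssim4^r\sigma(G_i)^2.
\]
The ball $B_2^{k_i}$ contains $3^{k_i}>N_{r+i}$ points that are
$1/3$-separated.  Hence
$\sqrt{k_i}\,\varepsilon_{r+i}(u)\ge(\mu_i-\omega_i)/6$, and
\[
 \sum_i\mu_i^2\lesssim h(u)^2+\sum_i\omega_i^2.
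\]
We now estimate the two terms in \eqref{eq:gaussian}.  First,
\[
 (\log n)\|u\|^2\lesssim r\sum_i\frac{(\mu_i+\omega_i)^2}{k_i}
 \lesssim\max_i\mu_i^2+\sum_i\omega_i^2,
\]
and $\max_i\mu_i\le\E\|\sum G_i\|$.  Second,
$\E\ell(u)^2=\E\|\sum\chi_iG_i\|^2$, where the $k_i\chi_i^2$ are
independent chi-square variables with $k_i$ degrees of freedom.  As
$\E\max\chi_i^2\le1+\sum\sqrt{2/k_i}\lesssim1$, contraction gives
$\E\ell(u)^2\lesssim\E\|\sum G_i\|^2$.  Square \eqref{eq:gaussian}, take
expectations, and use $\E\|G_i\|^2\le\mu_i^2+\sigma(G_i)^2$.
\end{proof}

\section{The distortion bound}\label{sec:distortion}

Let $T_2(E)$ and $C_2(E)$ be the suprema of $\ell(u)/a(u)$ and
$a(u)/\ell(u)$ over nonzero operators into $E$.  Kwapie\'n's theorem
\cite{Kwapien1972} gives
\begin{equation}\label{eq:kwapien}
 d(E)\le T_2(E)C_2(E)\le T_2(E)T_2(E^*).
\end{equation}
If $\dim E\le n$, both suprema can be computed, up to an absolute factor,
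on operators with $n$ columns \cite{Tomczak1979}.  We also use the duality
theorem of Artstein, Milman and Szarek \cite{AMS2004}: there is an absolute
integer $l_0$ such that every $u:\ell_2^n\to X$ satisfies
\begin{equation}\label{eq:duality}
 \varepsilon_{l+l_0}(u^*)\lesssim\varepsilon_l(u)\qquad(l\ge0).
\end{equation}

\begin{lemma}\label{lem:logtype}
Every $u:\ell_2^n\to X$ satisfies
$\ell(u)\lesssim\Kprof_X(\log2n)^{3/2}a(u)$.
\end{lemma}

\begin{proof}
Let $a(u)=1$.  Then
$u(B_2^n)\subseteq\conv\{\pm x_i/\|x_i\|:x_i\ne0\}$, so
$2^{l/2}\varepsilon_l(u)\le\Kprof_X\sqrt{\log2n}$.  Dudley's bound gives
$\ell(u)\lesssim\sum_l2^{l/2}\varepsilon_l(u^*)$.  Use
\eqref{eq:duality} for the terms with $2^l<n^2$.  The others sum to
$O(1)$, by the volumetric bound $\varepsilon_l(u^*)\lesssim2^{-2^l/n}$.
\end{proof}

In particular, a space with $\Kprof_X<\infty$ does not contain the spaces
$\ell_1^n$ uniformly.  It therefore has nontrivial type and finite cotype
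\cite{MaureyPisier1976}.

\begin{proof}[Proof of Theorem~\ref{thm:rate}\textup{(a)}]
Let $u:\ell_2^n\to X$ satisfy $a(u)=1$, and put $\phi(s)=\|V_s\|_{L^2}$.
We bound $\ell(u)$ from below by following $\phi$ through successive
scales.

Fix an integer $q\ge2$ such that $X$ has cotype $q$.  By H\"older's
inequality,
\begin{equation}\label{eq:start}
 \phi(s)^2\gtrsim_X\frac1s\,\E\Bigl(\sum_{i=1}^s\|Z_i\|^q\Bigr)^{2/q}
 \ge s^{2/q-1}.
\end{equation}
Let $m_i$ count the occurrences of the index $i$ among the $s$ samples.
Given these counts, $V_s$ has the law of $\sum_i(m_i/(sp_i))^{1/2}g_ix_i$.
For $s\ge n$ we have $sp_i\ge1/2$, and so
$\E\exp(m_i/(2sp_i))\le e$.  Contraction yields
\begin{equation}\label{eq:end}
 \phi(s)^2\le\ell(u)^2\,\E\max_i\frac{m_i}{sp_i}
 \lesssim(\log2n)\,\ell(u)^2\qquad(s\ge n).
\end{equation}

Apply Proposition~\ref{prop:cotype} to $r$ independent copies of $V_s$,
conditionally on the samples $Z_i$.  Their sum has the law of
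$\sqrt r\,V_{rs}$.  Averaging and using \eqref{eq:covariance}, we get
\[
 \phi(s)^2\lesssim\Kprof_X^2
 \bigl(\phi(rs)^2+4^r\ell(u)^2+4^rs^{-1/2}\phi(s)\bigr).
\]
Hence, with $B=C\Kprof_X\ge2$,
\begin{equation}\label{eq:step}
 \phi(s)\le B\phi(rs)+B^24^r\bigl(\ell(u)+s^{-1/2}\bigr).
\end{equation}
Choose
\[
 r=\Bigl\lfloor\frac{\log n}{(\log\log n)^2}\Bigr\rfloor,\qquad
 s_0=8^{qr},\qquad J=\Bigl\lceil\frac{\log n}{\log r}\Bigr\rceil.
\]
For large $n$ we have $\sqrt r\ge2B$, and $J$ applications of
\eqref{eq:step} give
\[
 \phi(s_0)\le B^J\phi(r^Js_0)+B^{J+2}4^r\ell(u)+2B^24^rs_0^{-1/2}.
\]
By \eqref{eq:start}, $\phi(s_0)\gtrsim_X8^rs_0^{-1/2}$, so the last term
is at most $\phi(s_0)/2$ for large $n$.  Since $r^Js_0\ge n$,
\eqref{eq:end} now gives
\[
 1/\ell(u)\le e^{O_X(r)}B^J=B^{(1+o(1))\log n/\log\log n},
\]
uniformly in $u$.  This bounds $C_2(E)$ for $\dim E\le n$.
Lemma~\ref{lem:logtype} bounds $T_2(E)$, and \eqref{eq:kwapien} yields
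$\Delta_X(n)\le(2B)^{\log n/\log\log n}$ for large $n$.
\end{proof}

\section{The log-Hilbertian decomposition}\label{sec:decomposition}

We need the following form of Pisier's $K$-convexity theorem
\cite{Pisier1982}.  If $X$ has nontrivial type, there is $\kappa<\infty$
such that, for any independent finitely valued variables
$Z_1,\ldots,Z_s$, the projection
\begin{equation}\label{eq:hoeffding}
 \Pi_1\xi=\sum_{i=1}^s\bigl(\E[\xi\mid Z_i]-\E\xi\bigr)
\end{equation}
has norm at most $\kappa$ on $L^2(X)$, and by duality on $L^2(X^*)$.
Indeed, Pisier proves that symmetric convolution semigroups of probability
measures on a compact abelian group are holomorphic on $L^2(X)$.  The
semigroup on $\mathbb T^{\mathbb N}$ that resamples each coordinate at rate
one is $\sum_de^{-dt}\Pi_d$, where $\Pi_d$ are the Hoeffding projections.
Thus $\Pi_1$ is one of its Fourier coefficients on a vertical segment of
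length $2\pi$.

The next lemma removes the logarithm from Lemma~\ref{lem:logtype} when the
weak variance is small.  It is in the spirit of Johnson's theorem that weak
Hilbert spaces are asymptotically Hilbertian \cite[Chapter~14]{Pisier1989}.

\begin{lemma}\label{lem:type}
Suppose that $\Kprof_X<\infty$.  Let $Z_1,\ldots,Z_s$ be independent copies
of a symmetric, finitely valued random vector $Z$ in $B_X$.  Then
\[
 \Bigl\|\sum_{i=1}^sZ_i\Bigr\|_{L^2}
 \lesssim(\kappa\Kprof_X)^2\sqrt s\,\bigl(1+s^5\sigma(Z)\bigr).
\]
\end{lemma}

\begin{proof}
After scaling, we may assume that $\sigma(Z)\le c_0s^{-5}$ for a small
absolute constant $c_0$.  Choose an odd map $x\mapsto x^\#$ from $X$ to
$X^*$ with $\|x^\#\|=\|x\|$ and $x^\#(x)=\|x\|^2$.  Let $S=\sum Z_i$, which
we may assume nonzero, and let $\xi=S^\#/\|S\|_{L^2}$.  By symmetry,
$\E[\xi\mid Z_i]=\psi(Z_i)$ for a single odd function $\psi$.  The function
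$b(z)=\langle\psi(z),z\rangle$ is even, and
\[
 \|\psi(Z)\|_{L^2}\le1,\qquad
 \Bigl\|\sum_i\psi(Z_i)\Bigr\|_{L^2}\le\kappa,\qquad
 \|S\|_{L^2}=s\,\E b(Z).
\]
Fix $\tau\ge s^{-1/2}$ and put $\theta=\Prob(b(Z)>\tau)$.  The lemma
follows by integration in $\tau$ once we show that
\begin{equation}\label{eq:tail}
 s\theta\lesssim(\kappa\Kprof_X/\tau)^2.
\end{equation}
If $s\theta<1$, L\'evy's inequality gives
$s\theta/2\le\Prob(\max_i\|\psi(Z_i)\|>\tau)\le2\kappa^2/\tau^2$.  Assume
therefore that $m=\lfloor s\theta\rfloor\ge1$.

Put $M=2^{12}m$.  For $i\le m$ and $j\le M$, let $(z_{ij},f_{ij})$ be
independent copies of $(Z,\psi(Z)/b(Z))$ conditioned on $b(Z)>\tau$.  Thus
$f_{ij}(z_{ij})=1$.  For $J\in\{1,\ldots,M\}^m$, set
\[
 z_J=\frac1m\sum_{i=1}^mz_{iJ_i},\qquad f_J=\sum_{i=1}^mf_{iJ_i}.
\]
Since $b$ is even, contraction gives
$\E\|\sum_i\mathbf 1_{\{b(Z_i)>\tau\}}\psi(Z_i)/b(Z_i)\|\le\kappa/\tau$.
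The number of nonzero summands is binomial, and is at least $m$ with
probability at least $1/2$.  Consequently, $\E\|f_J\|\le2\kappa/\tau$.
For $(i,j)\ne(i',j')$, independence gives
\[
 \E f_{ij}(z_{i'j'})^2\le\tau^{-2}\theta^{-2}\sigma(Z)^2\le s^3\sigma(Z)^2.
\]
The probability that one of these pairings exceeds $1/(8m)$ in absolute
value is thus at most $Cs^9\sigma(Z)^2$, which is less than $1/2$ if $c_0$
is small.  Fix an outcome for which none does and for which the average of
$\|f_J\|$ over $J$ is at most $4\kappa/\tau$.  At least half of the indices
$J$ then satisfy $\|f_J\|\le8\kappa/\tau$.  Call them good.

Choose $l$ with $2^l\le\frac m4\log_2M<2^{l+1}$.  By the definition of
$\Kprof_X$, the set $\conv\{z_{ij}\}$ has a partition into at most
$N_l\le M^{m/4}$ cells of diameter at most $C\Kprof_X/\sqrt m$.  One cell
contains $z_J$ for at least $M^{3m/4}/2>2^mM^{m/2}$ good indices.  This
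exceeds the size of a Hamming ball of radius $m/2$, so two of them, $J$ and
$J'$, differ in more than $m/2$ places.  Therefore
\[
 \frac14=\frac12-\frac{2m^2}{m}\cdot\frac1{8m}
 \le f_J(z_J-z_{J'})\lesssim\frac{\kappa\Kprof_X}{\tau\sqrt m},
\]
which proves \eqref{eq:tail}.
\end{proof}

Assume now that $X$ satisfies (ii).  Let $\mathcal S$ be the class
generated from the finite-dimensional subspaces of $X$ by taking
subspaces, quotients and duals.  Each member is a quotient of a subspace of
$X$ or of $X^*$.  Lifting finite sets shows that $\Kprof_E$ is uniformly
bounded on $\mathcal S$.  The same is true of the norm of
\eqref{eq:hoeffding}, and of the type $p$ constants for some $p>1$.  By
duality, $\mathcal S$ has uniform finite cotype, so Gaussian and Rademacher
averages are uniformly equivalent on $\mathcal S$ \cite{MaureyPisier1976}.
Finally, \eqref{eq:kwapien} and Lemma~\ref{lem:logtype} give
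\begin{equation}\label{eq:polylog}
 d(E)\lesssim_X\bigl(\log(2\dim E)\bigr)^3\qquad(E\in\mathcal S).
\end{equation}

\begin{lemma}\label{lem:width}
Let $Z$ be a random vector in $E\in\mathcal S$ with $\|Z\|_{L^2}\le1$, and
let $0<\eta\le1$.  There is a subspace $F\subseteq E$ with
$\dim F\lesssim_X\eta^{-4}$ such that $\E f(Z)^2\le\eta^2\|f\|^2$ for all
$f\in F^\perp$.
\end{lemma}

\begin{proof}
As long as possible, choose a unit functional $f_k$ that vanishes on
$y_1,\ldots,y_{k-1}$ and has $\|f_k(Z)\|_{L^2}>\eta$.  Then put
$\xi_k=f_k(Z)/\|f_k(Z)\|_{L^2}$ and $y_k=\E\xi_kZ$.  The $\xi_k$ are
orthonormal.  In the quotient $E_k=E/\bigcap_{i\le k}\ker f_i$, each of
$y_1,\ldots,y_k$ has norm greater than $\eta$.  Bessel's inequality and
\eqref{eq:polylog} give $k\eta^2\le d(E_k)^2\lesssim_X\sqrt k$.  Let $F$ be
the span of the $y_k$ when the process stops.
\end{proof}

\begin{proposition}\label{prop:HS}
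Let $k\ge1$, and let $E\in\mathcal S$ have dimension $n$.  Every
$u:\ell_2^M\to E$ satisfies
\[
 h(u)\lesssim_{X,k}a(u)+(\log_{(k)}n)\|u\|.
\]
\end{proposition}

\begin{proof}
By Carath\'eodory's theorem for cones, we can arrange that
$3\le M\le n^2+2$ without changing $uu^*$ or $a(u)$.  The ellipsoid is then
unchanged as well.  Put $D(M)=(\log M)^{120}$.  We first show that every
operator $u$ with $M\ge3$ columns and values in a member of $\mathcal S$
satisfies
\begin{equation}\label{eq:high}
 \sum_{2^l\ge D(M)}2^l\varepsilon_l(u)^2\lesssim_Xa(u)^2.
\end{equation}

Normalize $a(u)=1$, and let $p=\log M$ and $s=\lceil p^3\rceil$.
Lemma~\ref{lem:width} provides $F$ with $\dim F\lesssim_Xp^{60}$ such that
the quotient map $Q:E\to E/F$ satisfies $\|Qu\|\le s^{-5}$.  Form the model
\eqref{eq:model} for $Qu$.  Lemma~\ref{lem:type} and the equivalence of
Gaussian and Rademacher averages give $\E\|V_s\|\lesssim_X1$.

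The moment form of Talagrand's concentration inequality
\cite[Proposition~3.1]{GLZ2000} states that a sum $V=\sum\zeta_i$ of
independent centered vectors satisfies
\[
 \|V\|_{L^p}\lesssim\E\|V\|+\sqrt p\,\sigma(V)
 +p\,\bigl\|\max_i\|\zeta_i\|\bigr\|_{L^p}.
\]
For $V=V_s$ the last two terms are at most $\sqrt p\,s^{-5}$ and
$Cp^{3/2}s^{-1/2}$.  Hence $h(Qu)\lesssim_X1$ by
Lemma~\ref{lem:polytope}.  Lifting a net of $Qu(B_2^M)$ to $u(B_2^M)$ and
adding a volumetric net of $CB_F$, we obtain
\[
 \varepsilon_l(u)\lesssim\varepsilon_{l-1}(Qu)+2^{-2^{l-1}/\dim F}.
\]
When $2^l\ge D(M)$, we have $2^{l-1}/\dim F\gtrsim_X2^{l/2}$.  This proves
\eqref{eq:high}.

We next lower the threshold by sampling.  Let $M'=\lceil D(M)^4\rceil+2$.
By \eqref{eq:covariance} and Lemma~\ref{lem:logtype}, some outcome of the
operator $u'$ with columns $Z_i/\sqrt{M'}$, $i\le M'$, satisfies
\[
 a(u')\le\sqrt2,\qquad
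 \sup_{f\in B_{E^*}}\bigl|\|u'^*f\|_2^2-\|u^*f\|_2^2\bigr|
 \lesssim_X(M')^{-1/4}\le D(M)^{-1}.
\]
The two ellipsoids are thus at Hausdorff distance $O_X(D(M)^{-1/2})$, and
\[
 \sum_{2^l<D(M)}2^l\bigl(\varepsilon_l(u)-\varepsilon_l(u')\bigr)^2\lesssim_X1.
\]
Applying \eqref{eq:high} to $u'$ shows that \eqref{eq:high} holds for $u$
with $D(M')$ in place of $D(M)$.  After $k$ repetitions, the threshold is
$O_k((\log_{(k+1)}n)^{120})=O_k(\log_{(k)}n)$.  Below it, use
$\varepsilon_l(u)\le\|u\|$.
\end{proof}

The following standard observations hold in every finite-dimensional
space $E$.

\begin{lemma}\label{lem:split}
\textup{(a)} If $F\subseteq E$ has dimension $m$, there is a subspace $E_0$
of codimension at most $5^m$ on which $\|x\|\le3\dist(x,F)$.

\textup{(b)} If $E$ has an $L$-Euclidean subspace $G$ of codimension $m$,
then $E$ carries a projection of norm at most $3L$ whose range is
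$3L$-Euclidean and has codimension at most $5^m$.
\end{lemma}

\begin{proof}
For (a), choose at most $5^m$ functionals in $B_{E^*}$ whose maximum is at
least $\|y\|/2$ at each $y\in F$.  If $x$ is in their common kernel and
$y\in F$, then $\|y\|\le2\|x-y\|$, so $\|x\|\le3\|x-y\|$.

For (b), apply (a) to $G^\perp\subseteq E^*$.  Let $Q:E^*\to G^*$ be the
quotient map.  Let $R$ be the projection onto $QE_0$ that is orthogonal for
a Euclidean norm $L$-equivalent to the norm of $G^*$.  The projection
$(Q|_{E_0})^{-1}RQ$ factors through Hilbert space with constant at most
$3L$.  Its adjoint has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual},
\textup{(ii)}$\Rightarrow$\textup{(iii)}]
Let $E\subseteq X$ have dimension $n$, and put $D=\log_{(4)}n$.  Consider
operators $u$ and $v$ from Euclidean spaces into $E$ and $E^*$.  By
comparison of volumes, the $2^l$th singular value of $v^*u$ is at most
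$2\varepsilon_l(v^*u)$.  Also,
$\varepsilon_{l+1}(v^*u)\le\varepsilon_l(v^*)\varepsilon_l(u)$.  Hence
\eqref{eq:duality} and the Cauchy--Schwarz inequality bound the trace norm
of $v^*u$ by $Ch(u)h(v)$.  Proposition~\ref{prop:HS} now gives $c_X>0$ with
\begin{equation}\label{eq:trace}
 2c_X\|v^*u\|_{S_1}\le\Phi(u)+\Phi(v),\qquad
 \Phi(u)=a(u)^2+D^2\|u\|^2.
\end{equation}

For a symmetric $2$-tensor $t$ over $E$ or over $E^*$, define
$\Psi(t)=\inf\{\Phi(u):uu^*\ge t\}$.  Concatenating columns shows that
$\Psi$ is sublinear.  If $uu^*\ge\sum x_i\otimes x_i$ and
$vv^*\ge\sum f_i\otimes f_i$, then the operators with columns $x_i$ and
$f_i$ equal $uA$ and $vB$ for Euclidean contractions $A$ and $B$.  Thus
$\sum f_i(x_i)=\operatorname{tr}(B^*v^*uA)\le\|v^*u\|_{S_1}$, and
\eqref{eq:trace} yields
\[
 2c_X\sum_if_i(x_i)\le
 \Psi\Bigl(\sum_ix_i\otimes x_i\Bigr)+\Psi\Bigl(\sum_if_i\otimes f_i\Bigr).
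\]
On the symmetric tensors over $E\oplus E^*$, this says that a linear
functional is dominated on the positive cone by a sublinear function of
the two diagonal blocks.  The Hahn--Banach sandwich theorem supplies a
linear functional that lies above the former on the cone and below the
latter everywhere.  It vanishes on the off-diagonal block.  It is therefore
given by quadratic forms $\alpha$ on $E$ and $\beta$ on $E^*$, and
\[
 2c_Xf(x)\le\alpha(x)+\beta(f),\qquad
 \sum_i\alpha(x_i)\le\sum_i\|x_i\|^2+D^2\sup_{f\in B_{E^*}}\sum_if(x_i)^2.
\]
The analogous bound holds for $\beta$.  Both forms are nonnegative, since
$\Psi$ vanishes on negative tensors.

The separation argument in Pietsch's domination theorem now gives a
probability measure $\pi$ on $B_{E^*}$ such that
\[
 \alpha(x)\le\|x\|^2+D^2\int f(x)^2\,d\pi(f).
\]
Apply Lemma~\ref{lem:width} in $E^*$ with $\eta=1/D$.  We find a subspace
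$E_1\subseteq E$ of codimension $O_X(D^4)$ on which $\alpha(x)\le2\|x\|^2$.
In the same way, there is $F\subseteq E$ of dimension $O_X(D^4)$ such that
$\beta(f)\le2\|f\|^2$ on $F^\perp$.  By homogeneity
$c_Xf(x)\le\sqrt{\alpha(x)\beta(f)}$, so
\[
 c_X\dist(x,F)\le\sqrt{2\alpha(x)}\le2\|x\|\qquad(x\in E_1).
\]
With $E_0$ from Lemma~\ref{lem:split}(a), the space $E_0\cap E_1$ is
$O_X(1)$-Euclidean.  Its codimension is at most
$\exp(O_X(D^4))=o(\log\log n)$.  Lemma~\ref{lem:split}(b) provides the
required projection.
\end{proof}

\section{Upper bounds and the symmetric construction}\label{sec:construction}

We use three standard properties of $\gamma_2$ in a seminormed space; see
\cite[Chapter~2]{Talagrand2021}.  First, if $A_0$ is a singleton and
$\log|A_n|\lesssim2^n$, then
\begin{equation}\label{eq:nets}
 \gamma_2(W)\lesssim\sup_{x\in W}\sum_{n\ge0}2^{n/2}\dist(x,A_n).
\end{equation}
Second, $\gamma_2(W,d+d')\lesssim\gamma_2(W,d)+\gamma_2(W,d')$.  Both follow
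by taking common refinements and shifting the levels.  Third,
$\gamma_2(W)\lesssim\sqrt m\,\diam W$ in dimension $m$.

Call a set \emph{basic} if it has the form
\[
 W=\conv\bigcup_{m=1}^M2^{-m/2}T_m,\qquad
 0\in T_m\subseteq B_X,\quad\log|T_m|\le2^m.
\]
Every finite $T$ lies in a translate of $3\gamma_2(T)W$ for some basic $W$.
To see this, select a point in each cell of a nearly optimal admissible
sequence.  Let $T_m$ consist of $0$ and the normalized differences between
the points of level $m$ and their parents.  Thus $\Cprof_X$ is at most
three times the supremum of $\gamma_2(W)$ over basic sets.  In Hilbert
space that supremum is $O(1)$, by a Gaussian union bound and the majorizing
measure theorem.

\begin{lemma}\label{lem:glue}
Let $W_1,\ldots,W_M$ be convex sets containing $0$ in a seminormed space.
Suppose that nonempty finite sets $A_{j,n}$ satisfy $A_{j,n}=\{0\}$ for
$n<j$, and
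\[
 \sum_j\log|A_{j,n}|\lesssim2^n,\qquad
 \max_j\sup_{x\in W_j}\sum_{n\ge0}2^{n/2}\dist(x,A_{j,n})\le B.
\]
Then $\gamma_2(\conv\bigcup_jW_j)\lesssim B$.
\end{lemma}

\begin{proof}
Rounding convex coefficients upward, write a point of the hull as
$x=\sum\theta_jx_j$ with $x_j\in W_j$,
$\theta_j\in\{1,2^{-1},\ldots,2^{-j}\}$ and $\sum\theta_j\le3$.  Let $A_n$
consist of all sums $\sum_{j\le n}\theta_jy_j$ with such coefficients and
$y_j\in A_{j,n}$.  Then $\log|A_n|\le\log((n+1)!)+C2^n\lesssim2^n$, and
$\dist(x,A_n)\le\sum_j\theta_j\dist(x_j,A_{j,n})$.  Apply \eqref{eq:nets}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:dual}]
Clearly (i) implies (ii).  Assume (iii).  By repeatedly decomposing the
kernel, we may replace $\log(n+2)$ in the definition by any
$\log_{(k)}n$, with a constant depending on $X$ and $k$.

We first check that $X^*$ is log-Hilbertian.  An $n$-dimensional
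$E\subseteq X^*$ embeds with distortion at most $3$ into the dual of a
subspace of $X$ of dimension at most $5^n$.  That dual, and hence $E$, has
an $O_X(1)$-Euclidean subspace of codimension
$O_X(\log_{(4)}5^n)=O_X(\log_{(3)}n)$.  Lemma~\ref{lem:split}(b) gives the
claim.  It therefore suffices to bound $\Cprof_X$.

Let $W$ be basic.  Put $m_1=1$ and $m_{j+1}=2^{m_j+1}$, and let
\[
 W_j=\conv\bigcup_{m_j\le m<m_{j+1}}2^{-m/2}T_m,
\]
with $T_m=\{0\}$ for $m>M$.  Then $W_j\subseteq2^{-m_j/2}B_X$, and its span
has dimension $d_j\le N_{m_{j+1}}=2^{m_{j+2}/2}$.  Since
$\log_{(2)}d_j\lesssim2^{m_j}$, this span splits with uniform constants
into a Euclidean part and a part of dimension $O_X(2^{m_j})$.  The Hilbert
bound for basic sets and the dimension bound give
$\gamma_2(W_j)\lesssim_X1$.

For $n<m_j$, take $A_{j,n}=\{0\}$.  For $m_j\le n<m_{j+2}$, take one point
from each cell of level $n$ in a nearly optimal admissible sequence for
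$W_j$.  For $n\ge m_{j+2}$, take a $2^{-n}$-net of $W_j$ with
$\log|A_{j,n}|\lesssim nd_j\le n2^{n/2}$.  Each of these three ranges
contributes $O_X(1)$ to the chaining sum.  For fixed $n$, the second case
occurs for at most two indices $j$, and the third for at most $n$.
Lemma~\ref{lem:glue} gives $\gamma_2(W)\lesssim_X1$.
\end{proof}

We now construct $X_\lambda$ by interpolating between $\ell_2$ and
$\ell_4$, in a form dual to the scheme of \cite{DFJP1974}.  For $j\ge0$,
put $b_j=(j!)^6$ and
\[
 \|z\|_{[j]}=\lambda^{-j}\bigl(\|z\|_2^2+b_j^2\|z\|_4^2\bigr)^{1/2},\qquad
 Y=\Bigl(\bigoplus_{j\ge0}(\ell_2,\|\cdot\|_{[j]})\Bigr)_{\ell_2}.
\]
The map $Uy=\sum_jy_j$ is bounded from $Y$ to $\ell_4$, because
$\sum\lambda^{2j}b_j^{-2}<\infty$.  Let $X_\lambda=U(Y)$ with the quotient
norm.  The unit vectors form a symmetric basis of $X_\lambda$.  The
inequality
\[
 \|x+y\|^2+\|x-y\|^2\le2\|x\|^2+6\|y\|^2
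\]
holds in $\ell_2$ and $\ell_4$, and it passes to $\ell_2$-sums, subspaces
and quotients.  Hence $Y$ and $X_\lambda$ are $2$-smooth with an absolute
constant.

For $y\in Y$, write $\hat y_j=\lambda^{-j}b_jy_j$, and define
\[
 |y|^2=\sum_{j\ge0}\lambda^{-2j}\|y_j\|_2^2,\qquad
 \rho(y)^2=\sum_{j\ge1}j^{-12}\|\hat y_j\|_4^2.
\]
Both are at most $\|y\|_Y^2$.  Moving each $y_j$, $j\ge1$, to position
$j-1$ does not change $Uy$.  Therefore
\begin{equation}\label{eq:shift}
 \|Uy\|_{X_\lambda}\le\|y_0\|_{[0]}
 +\Bigl(\sum_{j\ge1}\|y_j\|_{[j-1]}^2\Bigr)^{1/2}
 \lesssim\lambda\bigl(|y|+\rho(y)\bigr).
\end{equation}
The norm $|\cdot|$ is Hilbertian.  For the seminorm $\rho$, the rate in
Maurey's empirical method \cite{Pisier1981} can be improved.

\begin{lemma}\label{lem:maurey}
Let $T\subseteq B_Y$ have at most $N$ points, where $N\ge2$, and let
$s\ge1$ be an integer.  Then $\conv T$ is covered by $\exp(Cs\log N)$ balls
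of $\rho$-radius $Cs^{-1/2}(\log2s)^{-3}$.
\end{lemma}

\begin{proof}
Since $Y$ has type $2$, sampling shows that each $x\in\conv T$ is within
$Cs^{-1/2}$, in $Y$, of an average $\bar x$ of $s$ points of $T$.  There
are at most $N^s$ such averages.  Put $y=x-\bar x$ and
$J=\lceil\sqrt{\log2s}\,\rceil$.  The components with $j>J$ contribute at
most $CJ^{-6}s^{-1/2}$ to $\rho(y)$.

Regard $z=(\hat y_j)_{1\le j\le J}$ as one scalar array.  Then
$\|z\|_2\lesssim b_Js^{-1/2}$.  Round its entries towards zero to multiples
of $\eta=b_Js^{-3/4}$, and call the result $z'$.  It has $O(\sqrt s)$
nonzero entries, each with $O(s^{1/4})$ possible values.  These entries
occur only at positions where the corresponding array of some $t\in T$ has
modulus at least $\eta/2$.  There are at most
$4Nb_J^2/\eta^2=4Ns^{3/2}$ such positions.  Hence the logarithm of the
number of possible $z'$ is $O(\sqrt s\log(Ns))=O(s\log N)$.  Finally,
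\[
 \|z-z'\|_4\le\eta^{1/2}\|z\|_2^{1/2}\lesssim b_Js^{-5/8}
 \lesssim s^{-1/2}(\log2s)^{-3},
\]
because $b_J=s^{o(1)}$.  On the first $J$ components, $\rho$ is at most an
absolute multiple of the $\ell_4$-norm of the array.  Thus $(\bar x,z')$
determines $x$ to the stated accuracy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}\textup{(b)}]
Since $Y$ is reflexive, $U(B_Y)=B_{X_\lambda}$.  Each basic set in
$X_\lambda$ is therefore the image of a basic set $W\subseteq Y$.  The
Hilbert bound gives $\gamma_2(W,|\cdot|)\lesssim1$.

For $\rho$, apply Lemma~\ref{lem:glue} to $W_m=2^{-m/2}\conv T_m$.  Take
$A_{m,n}=\{0\}$ for $n<m$.  For $n\ge m$, use Lemma~\ref{lem:maurey} with
$s=\lceil2^{n-m}/(n-m+1)^2\rceil$ to obtain
\[
 \log|A_{m,n}|\lesssim\frac{2^n}{(n-m+1)^2},\qquad
 \sup_{x\in W_m}\dist_\rho(x,A_{m,n})\lesssim\frac{2^{-n/2}}{(n-m+1)^2}.
\]
It follows that $\gamma_2(W,\rho)\lesssim1$.  By \eqref{eq:shift},
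$\Cprof_{X_\lambda}\lesssim\lambda$.

If $n\ge b_j^4$, every choice of signs satisfies
\[
 \Bigl\|\sum_{i=1}^n\pm e_i\Bigr\|_{X_\lambda}
 \le\lambda^{-j}\bigl(n+b_j^2\sqrt n\bigr)^{1/2}\le\lambda^{-j}\sqrt{2n}.
\]
The parallelogram identity then gives
$\Delta_{X_\lambda}(n)\ge\lambda^j\|e_1\|_{X_\lambda}/\sqrt2$.  The largest
such $j$ is $(1+o(1))\log n/(24\log\log n)$, which proves the lower bound.
\end{proof}

\section{Function lattices and $\ell_2$-sums}\label{sec:consequences}

The error terms in Proposition~\ref{prop:cotype} and Lemma~\ref{lem:type}
disappear when vectors can be split into sufficiently small pieces.

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
It suffices to show that $\Kprof_X<\infty$ makes $X$ Hilbertian.  In the
lattice case, put $X_0=X$.  Given $\eta>0$, we assign to each $x\in X_0$ a
finite family $(x^k)$ in $X$ such that
\[
 \Bigl\|\sum_k\pm x^k\Bigr\|=\|x\|,\qquad
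 \sup_{f\in B_{X^*}}\sum_kf(x^k)^2\le\eta^2.
\]
We require in addition that, for all finite families $(x_i)$ and for both
Gaussian and Rademacher coefficients,
\begin{equation}\label{eq:spread}
 \Bigl\|\sum_{i,k}\xi_{ik}x_i^k\Bigr\|_{L^2}
 \asymp_X\Bigl\|\sum_i\xi_ix_i\Bigr\|_{L^2}.
\end{equation}
In $\ell_2(X_0)$, take $x^k=M^{-1/2}e_k\otimes x$ for $k\le M$, with $M$
large.  In the lattice case, $X$ has finite cotype and is therefore order
continuous.  As it is nonatomic, $x$ is a finite sum of disjoint pieces
$x^k$ of arbitrarily small norm.  For $f\in B_{X^*}$ we have
$\sum f(x^k)^2\le\|x\|\max_k\|x^k\|$.  By the Khintchine--Maurey inequality
\cite[Theorem~1.d.6]{LindenstraussTzafriri1979}, both sides of
\eqref{eq:spread} are comparable to $\|(\sum|x_i|^2)^{1/2}\|$.

Apply Proposition~\ref{prop:cotype} to $G_i=\sum_kg_{ik}x_i^k$ and let
$\eta\to0$.  By \eqref{eq:spread}, $X_0$ has cotype $2$.  Next, let $Z$ be
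the model \eqref{eq:model} for an operator $u$ into $X_0$ with $a(u)\le1$.
Apply Lemma~\ref{lem:type} to $2^{-1/2}\sum_k\delta_kZ^k$, and let
$\eta\to0$ with $s$ fixed.  We obtain
$\|\sum_{i\le s}Z_i\|_{L^2}\lesssim_X\sqrt s$ for every $s$.  The central
limit theorem gives $\ell(u)\lesssim_X1$, so $X_0$ has type $2$.  By
Kwapie\'n's theorem, $X_0$ and $X$ are isomorphic to Hilbert spaces.
\end{proof}

\paragraph{The one-sided class.}
Theorem~\ref{thm:rate} determines the extremal distortion of spaces with
$\Cprof_X<\infty$, but it does not give a linear description of all such
spaces.  We do not know whether the inequality in
Proposition~\ref{prop:cotype}, with some constant, is sufficient in the
$2$-smooth class.  Nor do we know whether $\Kprof_X<\infty$ alone implies
$\Cprof_X<\infty$.

\end{document}
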